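\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Lie}{\mathfrak{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Explicit equations for infinite class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over every finite field $\F$, of characteristic $p$, we construct a function field whose Hilbert $p$-class field tower is infinite and can be written down completely. A single recursion of Artin--Schreier type generates all successive Hilbert class fields. We determine the $p$-class group of every layer, the decomposition law, and the Galois group. This group is described both by a finite presentation and as a group of noncommutative power series. Its lower central series can grow exponentially. The same equations contain many more class field towers: the Hilbert function of any quadratic algebra appears, in all degrees not divisible by six, in the lower central series of one of them. All rational places split in these towers, so the infinite ones are asymptotically good. The proofs use neither the Golod--Shafarevich inequality nor a modular interpretation.
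\end{abstract}

\section{Introduction}

Let $N(K)$ and $g(K)$ denote the number of rational places and the genus of a function field $K$ over $\F$. Ihara \cite{ihara} introduced the constant $A(q)=\limsup N(K)/g(K)$, taken as $g(K)\to\infty$, and Drinfeld and Vladut \cite{dv} proved that $A(q)\le\sqrt q-1$. Lower bounds come from asymptotically good towers, that is, towers in which $N/g$ has a positive limit.

Such towers have been obtained from modular curves, from explicit recursions, and from class field theory. The first two sources are closely related. Elkies \cite{elkies} recognized the recursive towers of Garcia and Stichtenoth \cite{gs} as Drinfeld modular towers, and Bassa and Beelen \cite{bb} derived recursions for Drinfeld modular towers in a systematic way. Good recursive towers are now known for all $q>3$; see \cite{bbgs,br} and the survey \cite{beelen}.

Class field towers are much less well understood. Serre \cite{serre} used them to show that $A(q)>0$ for every $q$. Their infinitude is deduced from the inequality of Golod and Shafarevich \cite{gsh}, which describes neither the fields in the tower nor its Galois group. For number fields, Ozaki \cite{ozaki} realized every finite $p$-group as the group of a $p$-class field tower, and noted that the structure of no infinite example had been determined. The closest results known to us concern other maximal extensions. Labute \cite{labute} computed the graded Lie algebras of certain tamely ramified pro-$p$ Galois groups over $\mathbb Q$. Ihara \cite{iharamod} characterized the elliptic modular tower by its ramification and the splitting of the supersingular points. We know of no published example of an infinite class field tower with equations for all of its layers.

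In this paper we give such equations. Let $p$ be the characteristic of $\F$, and let $K$ have at least one rational place. By the \emph{Hilbert $p$-class field} of $K$ we mean its maximal unramified abelian $p$-extension in which all rational places split completely. Its Galois group is the \emph{$p$-class group} of $K$, the $p$-part of the ideal class group of the ring of functions regular outside the rational places \cite{rosen}. Iterating this construction gives the \emph{$p$-class field tower} of $K$.

Fix $d\ge1$. Consider the directed graph with vertex set $\Z/6\Z$ and with $d$ arrows from $w$ to $w+1$ for each $w$. These are the arrows of \emph{type} $w$, and we call them even or odd according to $w$. Paths are written from left to right, and $|\pi|$ is the length of the path $\pi$. Our main result is the following (see Proposition~\ref{prop:z}, Theorem~\ref{thm:maximal} and Corollary~\ref{cor:layers}).

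\begin{theorem}\label{thm:main}
For every finite field $\F$ and every $d\ge1$ there are a function field $F$ over $\F$ and functions $z_a\in F$, one for each arrow $a$, with the following properties. Put $y_\emptyset=1$, and define $y_\pi$ for all paths by
\begin{equation}\label{eq:rec}
y_{\pi a}^q-y_{\pi a}=
\begin{cases}
z_a\,y_\pi & \text{if $a$ is even},\\
z_a\,y_\pi^q & \text{if $a$ is odd}.
\end{cases}
\end{equation}
For $n\ge0$ let $K_n=F(y_\pi : |\pi|<5\cdot 2^n)$.
\begin{enumerate}
\item The constant field of $K_n$ is $\F$, and $K_{n+1}$ is the Hilbert $p$-class field of $K_n$. The tower $(K_n)_{n\ge0}$ is infinite and asymptotically good.
\item The $p$-class group of $K_n$ is elementary abelian of order $q^{e_n}$, where
$$e_n=\sum_{5\cdot2^n\le m<5\cdot2^{n+1}}(6d^m-\nu_m)$$
and $\nu_m$ is the number of closed paths of length $m$ up to rotation.
\item The Galois group of $\bigcup_nK_n$ over $F$ is the closed subgroup $G$ of the units of the completed path algebra generated by the elements $1+\lambda a$, with $\lambda\in\F$ and $a$ an arrow.
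\end{enumerate}
\end{theorem}

The functions $z_a$ are found by interpolation, and $F$ may be taken to be $\F(x)$ if $q$ is large compared with $d$. A finite presentation of $G$ is given in Corollary~\ref{cor:presentation}, and the decomposition law in Proposition~\ref{prop:frob}. Once this tower is known, the class field towers of its subfields can be computed too. This gives our second result, proved in Section~\ref{sec:sub}. We write $\gamma_m$ for the closed lower central series.

\begin{theorem}\label{thm:algebra}
Let $R$ be the quotient of the free algebra $\F\langle t_1,\dots,t_d\rangle$ by homogeneous relations of degrees $2$, $3$ or $4$. There is an explicit Galois subextension $K_R/F$ of $K_0/F$ such that the Galois group $G_R$ over $F$ of the $p$-class field tower of $K_R$ has an explicit finite presentation and satisfies
$$\gamma_m(G_R)/\gamma_{m+1}(G_R)\cong R_m^{\oplus 6}\qquad\text{whenever } 6\nmid m.$$
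The tower of $K_R$ is finite if and only if $R$ is finite dimensional.
\end{theorem}

These are results about the structure of class field towers. The limits of our towers are small and give no new bound on $A(q)$. The method also requires $p$ to be the characteristic.

Equation~(\ref{eq:rec}) is a Lang equation $Y^{(q)}=YA$. The use of such equations to construct Galois extensions goes back to Lang \cite{lang}; see \cite{abrashkin} for nilpotent groups and \cite{maier} for groups over power series rings. Two further points are needed here. First, we must obtain an infinite Galois group with finite inertia groups. For this, the poles of each $z_a$ have to be compensated by zeros of the functions attached to neighbouring arrows. The alternating exponent in (\ref{eq:rec}) makes this possible although a function has as many poles as zeros. Second, we must show that no unramified $p$-extension has been missed. We arrange that the six inertia groups contain a complete set of defining relations for $G$. Then it is enough to check extensions of $F$ of degree $p$.

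\section{The tower $(L_m)_{m\ge1}$}\label{sec:tower}

From now on paths are nonempty unless stated otherwise. A path is \emph{closed} if its two endpoints coincide, that is, if its length is divisible by $6$. Otherwise it is \emph{open}. Let $\Lambda_m$ be the $\F$-vector space with basis the paths of length $m$. The product of two paths is their concatenation if this is defined, and zero otherwise. Put
$$U_m=1+\prod_{j\ge m}\Lambda_j,\qquad U=U_1.$$
Then $U$ is a pro-$p$ group, the $U_m$ are normal in $U$, and $U_m/U_{m+1}=\Lambda_m$.

Let functions $z_a$ in a function field $F$ be given. Let $Z_0$, respectively $Z_1$, be the sum of the $z_aa$ over the even, respectively odd, arrows. Put $Y=1+\sum_\pi y_\pi\pi$, and let $Y^{(q)}$ be obtained by raising the coefficients to the power $q$. Equation~(\ref{eq:rec}) says that $Y^{(q)}-Y=YZ_0+Y^{(q)}Z_1$. Since $Z_1^2=0$, this is equivalent to
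\begin{equation}\label{eq:lang}
Y^{(q)}=YA,\qquad A=(1+Z_0)(1+Z_1).
\end{equation}
Fix a solution $Y$ over a separable closure $F^{\rm sep}$. The other solutions are the $uY$ with $u\in U$. Hence $\sigma(Y)=\rho(\sigma)^{-1}Y$ defines a continuous homomorphism $\rho:\Gal(F^{\rm sep}/F)\to U$. A different solution gives a conjugate of $\rho$ by an element of $U$.

\begin{definition}
We put $L_m=F(y_\pi:|\pi|<m)$ and $L=\bigcup_mL_m$. Thus $L_m$ is the fixed field of $\rho^{-1}(U_m)$, and $K_n=L_{5\cdot2^n}$.
\end{definition}

We now choose $F$ and the $z_a$. Write $q=p^f$, and let $\Tr$ be the trace from $\F$ to $\Fp$.

\begin{lemma}\label{lem:base}
There is a function field $F$ over $\F$ with class number prime to $p$ and $N(F)>18df$.
\end{lemma}
\begin{proof}
Start with $\F(x)$ and its place $\infty$. Choose a function $g$ whose only pole is $\infty$, of order prime to $p$, and which vanishes at all other rational places. Adjoin a root of $X^p-X-g$. The place $\infty$ is totally ramified, no other place ramifies, and the other rational places split. By the Deuring--Shafarevich formula \cite{subrao} the $p$-rank remains zero, so the class number is prime to $p$. Now repeat this step.
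\end{proof}

Fix such an $F$ and let $S$ be its set of rational places. Choose six distinct places $Q_v$, $v\in\Z/6\Z$, of a common degree $\delta\ge2$.

There are $18d$ pairs $(v,a)$ in which the arrow $a$ has type $v+1$, $v+2$ or $v+3$. Assign to these pairs disjoint subsets of $S$ of size $f$. For each pair choose a function $g_{v,a}$ whose only pole is $Q_v$, whose values on the assigned subset form an $\Fp$-basis of $\F$, and which vanishes on the rest of $S$. By the Riemann--Roch theorem we may take the pole orders to be distinct and prime to $p$. Let $c$ be the largest of them. All $g_{v,a}$ vanish at some place of $S$. Therefore, for $\lambda_{v,a}\in\F$,
\begin{equation}\label{eq:indep}
P\mapsto\Tr\Big(\sum\lambda_{v,a}g_{v,a}(P)\Big)\text{ is constant on }S\quad\Longrightarrow\quad\text{all }\lambda_{v,a}=0.
\end{equation}

Let $M$ be a large integer, and put
$$(q_w,m_w)=(1,7M)\text{ for even }w,\qquad (q_w,m_w)=(q,10M)\text{ for odd }w.$$
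So $q_w$ is the exponent of $y_\pi$ in (\ref{eq:rec}) when $a$ has type $w$. For the $d$ arrows $a$ of type $w$, choose distinct integers $n_a$ prime to $p$ with $m_w-2d<n_a\le m_w$. We take $M$ so large that all $n_a>c$.

\begin{proposition}\label{prop:z}
If $M$ is large enough, then for each arrow $a$, of type $w$ say, there is $z_a\in F$ such that
\begin{enumerate}
\item[(Z1)] $z_a$ is regular outside the six places $Q_v$ and vanishes on $S$;
\item[(Z2)] $\ord_{Q_w}z_a>m_w/q^2+3c$;
\item[(Z3)] $\ord_{Q_{w+1}}z_a>q_wm_{w-1}/q+3qc$;
\item[(Z4)] $\ord_{Q_{w+2}}z_a=-n_a$;
\item[(Z5)] $z_a-g_{v,a}$ is regular at $Q_v$ for $v=w+3,w+4,w+5$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\alpha$ and $\beta$ be the least integers exceeding the bounds in (Z2) and (Z3), and put
$$D=(n_a-1)Q_{w+2}-\alpha Q_w-\beta Q_{w+1}-\sum_{P\in S}P.$$
Up to an error bounded independently of $M$, its degree is
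$$\delta\big(m_w(1-q^{-2})-q_wm_{w-1}/q\big).$$
This is at least $\delta(21/4-5)M$ for even $w$, and at least $\delta(15/2-7)M$ for odd $w$. So $\deg D>2g(F)-2$ for large $M$. By the Riemann--Roch theorem there is then a function with the polar parts required in (Z5) whose divisor is at least $-D$ at all other places. Adding an element of $\mathcal L(D+Q_{w+2})\setminus\mathcal L(D)$ gives $z_a$.
\end{proof}

We fix these functions for the rest of the paper.

\begin{example}
If $q\ge18df$, we can take $F=\F(x)$ and let the $Q_v$ be irreducible quadratic polynomials. With the notation of the proof, and for large $M$, we may then take
$$z_a=\frac{(x^q-x)\,Q_w^{\alpha}\,Q_{w+1}^{\beta}\,h_a}{Q_{w+2}^{n_a}\,(Q_{w+3}Q_{w+4}Q_{w+5})^c}.$$
Here $h_a$ is the unique polynomial of degree less than $6c+2$ such that $h_a\equiv1 \pmod{Q_{w+2}}$ and (Z5) holds.
\end{example}

\section{The group $G$}\label{sec:group}

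This section is purely group theoretic. Let $G\subset U$ be the group defined in Theorem~\ref{thm:main}, and put $G_m=G\cap U_m$. Our convention is $[g,h]=ghg^{-1}h^{-1}$. For open paths $\pi:i\to j$ and $\pi':i'\to j'$, the elements $x(\lambda\pi)=1+\lambda\pi$ satisfy the Steinberg relations
\begin{align}
x(\lambda\pi)\,x(\mu\pi)&=x((\lambda+\mu)\pi),\tag{S1}\\
[x(\lambda\pi),x(\mu\pi')]&=1&&\text{if $j\ne i'$ and $j'\ne i$},\tag{S2}\\
[x(\lambda\pi),x(\mu\pi')]&=x(\lambda\mu\,\pi\pi')&&\text{if $j=i'$ and $j'\ne i$}.\tag{S3}
\end{align}
We call a factorization $\pi=\pi_1\pi_2$ of an open path $\pi:i\to j$ \emph{admissible} if the vertex at the cut is different from $i$ and $j$. Every open path of length at least two has one: cut after the first arrow, or after the second if $j=i+1$.

\begin{definition}
For $v\in\Z/6\Z$, let $B_v$ be the group of all $1+r$, where $r$ is a linear combination of paths that do not visit $v$.
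\end{definition}

These paths consist of arrows of types $v+1,\dots,v+4$ and have length at most four. So $B_v$ is finite and $B_v\cap U_5=1$. By (S3), $B_v$ is contained in $G$ and has commutator subgroup $B_v\cap U_2$.

We need one known result, which concerns the case $d=1$. In this case call the arrows $c_1,\dots,c_6$, in cyclic order. Send $c_j$ to the matrix unit $E_{j,j+1}$ for $j\le5$, and $c_6$ to $tE_{6,1}$. This identifies $U$ with the group of $6\times 6$ matrices over $\F[[t]]$ that are upper unitriangular modulo $t$. Let $I=U\cap\SL_6(\F[[t]])$.

\begin{lemma}\label{lem:iwahori}
For $d=1$, the elements $1+\lambda\pi$ with $\pi$ open and the relations {\rm(S1)--(S3)} present a group whose pro-$p$ completion is $I$.
\end{lemma}
\begin{proof}
We follow Capdeboscq, Lubotzky and R\'emy \cite[\S2]{clr}. The group $\Gamma=I\cap\SL_6(\F[t])$ is the positive unipotent subgroup of the Kac--Moody group $\SL_6(\F[t,t^{-1}])$. By a theorem of Tits (\cite{tits}, see also \cite[Theorem 8.85]{ab}), it is presented by the root groups of the positive real roots and the commutator relations for prenilpotent pairs. Here the positive real roots are the open paths, and a pair is prenilpotent unless it has the form $i\to j$, $j\to i$. So the relations are (S1)--(S3).

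By the congruence subgroup property of $\SL_6(\F[t])$ \cite{bms}, the profinite completion of $\Gamma$ is $I\times\prod_{\mathfrak p\ne(t)}\SL_6(\mathcal O_{\mathfrak p})$, where the $\mathcal O_{\mathfrak p}$ are the completions of $\F[t]$. The groups $\SL_6(\mathcal O_{\mathfrak p})$ are perfect, so the maximal pro-$p$ quotient is $I$.
\end{proof}

For a closed path $\omega=a\pi$ with first arrow $a$, let $\tau\omega=\pi a$ be its rotation. Put $\g_m=\Lambda_m$ if $6\nmid m$. If $6\mid m$, let $\g_m\subset\Lambda_m$ be the span of the elements $\omega-\tau\omega$. In both cases
\begin{equation}\label{eq:dim}
\dim\g_m=6d^m-\nu_m.
\end{equation}
The Lie algebra calculation in the next proof is modelled on \cite{kl}. In characteristic $p$ it leaves room for additional central elements, and we use Lemma~\ref{lem:iwahori} to exclude them.

\begin{proposition}\label{prop:steinberg}
Let $\Sigma$ be the pro-$p$ completion of the group with generators $x(\lambda\pi)$, for $\lambda\in\F$ and $\pi$ open, and relations {\rm(S1)--(S3)}. The natural map $\Sigma\to G$ is an isomorphism. Moreover $\gamma_m(G)=G_m$ and $G_m/G_{m+1}=\g_m$.
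\end{proposition}
\begin{proof}
Admissible factorizations show that $\Sigma$ is topologically generated by the $x(\lambda a)$ with $a$ an arrow, and that $x(\lambda\pi)\in\gamma_{|\pi|}(\Sigma)$. Let $\Lie=\bigoplus_m\Lie_m$ be the Lie ring of the lower central series of $\Sigma$, and let $X(\lambda\pi)\in\Lie_{|\pi|}$ be the class of $x(\lambda\pi)$. Since $\bigcap_m\gamma_m(\Sigma)=1$, it suffices to show that the natural map $\Lie_m\to\Lambda_m$ is injective with image $\g_m$.

For multiples $r:i\to j$ and $s:j\to i$ of open paths, write $\langle r,s\rangle=[X(r),X(s)]$. If $r=r_1r_2$ is an admissible factorization, the Jacobi identity gives
\begin{equation}\label{eq:cyclic}
\langle r_1r_2,s\rangle=\langle r_1,r_2s\rangle+\langle r_2,sr_1\rangle.
\end{equation}

We claim that $\Lie_m$ is additively generated by the $X(\lambda\pi)$ if $6\nmid m$, and by the $\langle\lambda a,\mu\pi\rangle$ with $a$ an arrow if $6\mid m$. We use induction and $\Lie_m=[\Lie_1,\Lie_{m-1}]$. The step follows from (S2) and (S3) unless $6\mid m-1$. In that case we have to consider $[X(\lambda b),\langle r,s\rangle]$ for an arrow $b$. By (\ref{eq:cyclic}), applied to the longer of $r$ and $s$, we may assume that the set $\{i,j\}$ of endpoints of $r$ is not the set of endpoints of $b$. Expand by the Jacobi identity. The bracket of $X(\lambda b)$ with $X(r)$ or $X(s)$ is zero or of the form $X(r')$, where $r'$ has an endpoint outside $\{i,j\}$. So the remaining bracket is again evaluated by (S2) or (S3). This proves the claim, and settles the case $6\nmid m$.

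Now let $6\mid m$. For a closed path $\omega=a\pi$ of length $m$ put $H(\lambda\omega)=\langle\lambda a,\pi\rangle$. This is additive in $\lambda$, and its image in $\Lambda_m$ is $\lambda(\omega-\tau\omega)$. Write $\omega=\omega_0^e$ with $e$ maximal, so that the rotation orbit of $\omega$ has $|\omega_0|$ elements. We will show that
\begin{equation}\label{eq:two}
\langle\lambda a,\mu\pi\rangle=H(\lambda\mu\omega)\qquad\text{and}\qquad\sum_{0\le n<|\omega_0|}H(\lambda\tau^n\omega)=0.
\end{equation}
This finishes the proof. Indeed, by the first identity every element of $\Lie_m$ has the form $\sum_\omega H(\lambda_\omega\omega)$. If its image in $\Lambda_m$ is zero, then $\lambda_\omega$ is constant on rotation orbits, and the element vanishes by the second identity.

Write $\omega_0=a_1\cdots a_5s$ with arrows $a_j$ and an open path $s$. Consider the substitution $c_j\mapsto a_j$ for $j\le5$ and $c_6\mapsto s$. It respects (S1)--(S3), so Lemma~\ref{lem:iwahori} gives a continuous homomorphism $\theta:I\to\Sigma$. Let $I_n$ be the filtration of $I$ by path length. If $6\mid n$, the determinant condition forces the elements of $I_n/I_{n+1}$ to have trace zero. By successive approximation, $I_{6e+1}$ is therefore topologically generated by elements $1+\lambda\eta$ with $\eta$ open and $|\eta|>6e$, together with commutators $[1+\lambda c_j,1+\eta]$ with $c_j\eta$ closed and $|c_j\eta|>6e$. The substitution turns a path of length greater than $6e$ into one of length greater than $m$. Hence $\theta(I_{6e+1})\subset\gamma_{m+1}(\Sigma)$.

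Let $c_j\eta_j$ be the closed path of length $6e$ beginning with $c_j$. The two elements
$$[1+\lambda c_1,1+\mu\eta_1]\,[1+\lambda\mu c_1,1+\eta_1]^{-1}\qquad\text{and}\qquad\prod_{j=1}^6[1+\lambda c_j,1+\eta_j]$$
lie in $I_{6e+1}$. Applying $\theta$ to the first gives the first identity in (\ref{eq:two}), which thus holds for all closed paths. Applying $\theta$ to the second gives
\begin{equation}\label{eq:six}
\sum_{n=0}^4H(\lambda\tau^n\omega)+\langle\lambda s,s'\rangle=0,\qquad\text{where }ss'=\tau^5\omega.
\end{equation}
Finally, (\ref{eq:cyclic}) and the first identity imply, by induction on $|\eta|$, that
$$\langle\lambda\eta,\mu\eta'\rangle=\sum_{0\le n<|\eta|}H(\lambda\mu\,\tau^n(\eta\eta'))$$
for all open paths $\eta,\eta'$ with $\eta\eta'$ closed. Inserting this in (\ref{eq:six}) gives the second identity.
\end{proof}

The following criterion will let us recognize $G$ as a Galois group. The commutator calculations are of the kind familiar from Steinberg groups \cite[\S5]{milnor}. For related presentations over free algebras see \cite{km,ej}.

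\begin{proposition}\label{prop:criterion}
Let $\varphi:\widetilde G\to G$ be a surjection of pro-$p$ groups. Suppose that every continuous homomorphism $\widetilde G\to\Fp$ factors through $\varphi$, and that $\varphi$ has a homomorphic section over each $B_v$. Then $\varphi$ is an isomorphism.
\end{proposition}
\begin{proof}
If $\ker\varphi\ne1$, it has a closed subgroup of index $p$ that is normal in $\widetilde G$. The quotient $E$ is a central extension of $G$ by $\Z/p\Z$ with sections $s_v:B_v\to E$. We will lift the elements $1+\lambda\pi$ to elements of $E$ satisfying (S1)--(S3). Proposition~\ref{prop:steinberg} then gives $E\cong G\times\Z/p\Z$, contrary to the first hypothesis.

For multiples $r:i\to j$ and $r':i'\to j'$ of open paths, let $\{r,r'\}\in E$ be the commutator of lifts of $1+r$ and $1+r'$. It does not depend on the lifts. We first show that
\begin{equation}\label{eq:commute}
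\{r,r'\}=1\qquad\text{if $j\ne i'$ and $j'\ne i$}.
\end{equation}
If neither path visits some vertex $v$, this follows by using $s_v$. Otherwise one of them, say $r$, passes through a vertex outside $\{i,j,i',j'\}$. Cut it there as $r=r_1r_2$. Both $1+r_1$ and $1+r_2$ commute with $1+r'$. Conjugation by a lift of $1+r'$ thus changes their lifts by central elements, and so it fixes $\{r_1,r_2\}$. This last element is a lift of $1+r$, which proves (\ref{eq:commute}).

Next let $r=r_1r_2r_3$, where the two endpoints and the two vertices at the cuts are all distinct. Let $x_n$ lift $1+r_n$, and put $x_{12}=[x_1,x_2]$ and $x_{23}=[x_2,x_3]$. By (\ref{eq:commute}), $x_1$ commutes with $x_3$, and $x_{23}$ commutes with both $x_{12}$ and $[x_{12},x_3]$. Hence
$$[x_1,x_{23}]=[x_{12}x_2,x_3]\,x_{23}^{-1}=x_{12}x_{23}x_{12}^{-1}\,[x_{12},x_3]\,x_{23}^{-1}=[x_{12},x_3].$$
In other words,
\begin{equation}\label{eq:assoc}
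\{r_1,r_2r_3\}=\{r_1r_2,r_3\}.
\end{equation}

We now define the lifts. For each arrow $a$ choose a vertex $v$ that it does not visit, and put $x(\lambda a)=s_v(1+\lambda a)$. Put $x(0)=1$. For a nonzero multiple $r$ of a longer open path, put $x(r)=\{r_1,r_2\}$, where $r=r_1r_2$ is an admissible factorization with the scalar distributed in any way.

This is independent of the choices. If the path misses a vertex $v$, the result is $s_v(1+r)$. Otherwise it has admissible cuts at four different vertices. Two factorizations cut at different vertices give the same result by (\ref{eq:assoc}), and two cut at the same vertex can both be compared with a third.

Relation (S2) is (\ref{eq:commute}), and (S3) holds by definition. Relation (S1) is clear for arrows. For longer paths it follows from (\ref{eq:commute}) and the identity $[gg',h]=g[g',h]g^{-1}[g,h]$.
\end{proof}

\begin{corollary}\label{cor:presentation}
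As a pro-$p$ group, $G$ has the following finite presentation. The generators are the $x(\lambda\pi)$ with $\lambda\in\F$ and $|\pi|\le4$. The relations are those instances of {\rm(S1)--(S3)} in which some vertex is visited by none of the paths involved.
\end{corollary}
\begin{proof}
The relations among paths missing $v$ present $B_v$, since they allow any word to be collected into an ordered product with one factor for each path. So the presented group maps onto $G$ with sections over the $B_v$. Its abelianization is generated by the $x(\lambda a)$ and is therefore $\Lambda_1=G/G_2$. Now apply Proposition~\ref{prop:criterion}.
\end{proof}

\begin{lemma}\label{lem:conj}
Every conjugate of $B_v$ by an element of $U$ is a conjugate of $B_v$ by an element of $G$.
\end{lemma}
\begin{proof}
Let $T_v\subset U$ be the closed subgroup of series involving only paths from $v$ to $v$. It centralizes $B_v$. Every closed path has a rotation that starts at $v$, so $\Lambda_m$ is the sum of $\g_m$ and the image of $T_v\cap U_m$. Successive approximation and compactness give $U=GT_v$.
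\end{proof}

\begin{lemma}\label{lem:derived}
If $3\nmid m$, the closed commutator subgroup of $G_m$ is $G_{2m}$.
\end{lemma}
\begin{proof}
One inclusion is clear. For the other it suffices to show that, for $n\ge2m$, the space $\g_n$ is the sum of the $[\g_l,\g_{n-l}]$ with $l,n-l\ge m$.

Let $\pi=\pi_1\pi_2$ be open of length $n$, with $|\pi_1|=m$. Then $\pi_1$ is open. If $\pi_2$ is open too, then $\pi=[\pi_1,\pi_2]$. Otherwise $\pi=[\pi_1,\pi_2-\pi_2']$, where $\pi_2'$ is a rotation of $\pi_2$ that starts at neither endpoint of $\pi$.

Let $\omega$ be closed of length $n$. Then $n>2m$, since $6\nmid2m$. For $l\in\{m,m+1\}$ write $\omega=\pi_1\pi_2$ with $|\pi_1|=l$. If the factors are open, then $\omega-\tau^l\omega=[\pi_1,\pi_2]$. If they are closed, then $\omega-\tau^l\omega=[\pi_1-\pi_1',\pi_2-\pi_2']$, where the rotations are chosen so that $\omega,\pi_1',\pi_2'$ start at three different vertices. Subtracting the results for the two values of $l$ gives $\tau^m\omega-\tau^{m+1}\omega$. These elements span $\g_n$.
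\end{proof}

\section{The ramification and splitting loci of $L/F$}\label{sec:local}

For $g\in F$ let $\chi_g:\Gal(F^{\rm sep}/F)\to\Fp$ be the character $\sigma\mapsto\sigma(u)-u$, where $u^p-u=g$. It is unramified where $g$ is regular, and ramified where $g$ has a pole of order prime to $p$. At a rational place $P$ where $g$ is regular, its value on Frobenius is $\Tr g(P)$. Since $y_a^q-y_a=z_a$, we have
\begin{equation}\label{eq:char}
\chi_{\sum\lambda_az_a}(\sigma)=\Tr\Big(\sum_a\lambda_a(\sigma(y_a)-y_a)\Big).
\end{equation}
So these characters are exactly the composites of $\rho$ with the $\Fp$-linear forms on $U/U_2=\Lambda_1$.

\begin{proposition}\label{prop:local}
The extension $L/F$ is unramified outside the six places $Q_v$, and every place of $S$ splits completely. The image under $\rho$ of any inertia group above $Q_v$ is a conjugate of $B_v$ by an element of $G$.
\end{proposition}
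\begin{proof}
Outside the $Q_v$ all $y_\pi$ are integral, so the equations (\ref{eq:rec}) define unramified extensions. Over a complete field, an equation $y^q-y=b$ with $\ord b>0$ has exactly one root of positive valuation. We call it the \emph{small root}. It lies in the field and has the same valuation as $b$. At $P\in S$ all $z_a$ vanish, so the small roots give a solution of (\ref{eq:rec}) in the completion $F_P$. Hence $P$ splits completely.

Now work over a separable closure of the completion at $Q_v$, with $\ord$ extending $\ord_{Q_v}$. Put $m=m_v=m_{v+4}$. By Proposition~\ref{prop:z} we have the following bounds.
$$
\begin{array}{c|c|c|c|c}
\text{type of }a & v & v+1,\ v+2,\ v+3 & v+4 & v+5\\ \hline
\ord z_a & >m/q^2+3c & \ge-c & \ge-m & >q_{v+5}\,m/q+3qc
\end{array}
$$
We construct a particular solution $Y$. For the paths that miss $v$ we choose arbitrary roots. Then $\ord y_\pi\ge-3c$ if $\pi$ ends in an arrow of type $v+1$, $v+2$ or $v+3$, and $\ord y_\pi\ge-m/q-3c$ if it ends in an arrow of type $v+4$.

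For a path $\pi a$ that visits $v$, we claim that the right hand side of (\ref{eq:rec}) has positive valuation, and we take the small root. We argue by induction on the length; here $\pi$ may be empty.
\begin{itemize}
\item If $a$ has type $v+5$, then $\ord y_\pi\ge-m/q-3c$ in every case, and the claim follows from the table.
\item If $a$ has type $v$, then $\pi$ is empty or visits $v$. So the valuation exceeds $m/q^2+3c$.
\item If $a$ has type $v+j$ with $1\le j\le3$, then $\pi$ visits $v$. Starting from the previous case, we find successively that the valuation exceeds $q_{v+1}\cdots q_{v+j}\,(m/q^2+(3-j)c)$.
\item If $a$ has type $v+4$, then again $\pi$ visits $v$, and the valuation exceeds $q_{v+1}\cdots q_{v+4}\,m/q^2-m$. This number is zero, because exactly two of four consecutive types are odd.
\end{itemize}
This proves the claim.

Let $\sigma$ lie in the local Galois group, and write $\sigma(Y)=uY$ with $u\in U$. Let $u'\in B_v$ be obtained from $u$ by deleting all paths that visit $v$. The solutions $\sigma(Y)$ and $u'Y$ have the same coefficients at paths that miss $v$. Both have coefficients of positive valuation at all other paths. By the uniqueness of small roots they are equal, so $u\in B_v$. Thus, after conjugation in $U$, the map $\rho$ sends the decomposition group into $B_v$.

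By (Z4) and (Z5), the $z_a$ for arrows $a$ missing $v$ have poles at $Q_v$ of distinct orders prime to $p$. Every nonzero linear combination of them therefore defines a ramified character. By (\ref{eq:char}) the inertia group maps onto $B_v/(B_v\cap U_2)$. This is the abelianization of the $p$-group $B_v$, so the inertia group maps onto $B_v$. Lemma~\ref{lem:conj} completes the proof.
\end{proof}

\begin{corollary}\label{cor:galois}
The map $\rho$ identifies $\Gal(L/F)$ with $G$ and $\Gal(L/L_m)$ with $G_m$. The extension $L/K_0$ is unramified. Every finite subextension of $L/F$ has constant field $\F$, and its rational places are exactly the places above $S$.
\end{corollary}
\begin{proof}
The class number of $F$ is prime to $p$, so $F$ has no nontrivial unramified Galois $p$-extension in which $S$ splits. Hence $\Gal(L/F)$ is topologically generated by inertia groups, and the image of $\rho$ lies in $G$. It maps onto $\Lambda_1=G/\gamma_2(G)$, so it equals $G$. The extension $L/K_0$ is unramified because $B_v\cap U_5=1$ and $U_5$ is normal. The last statement holds because $S$ splits completely.
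\end{proof}

Equation~(\ref{eq:lang}) also gives the decomposition of all unramified places.

\begin{proposition}\label{prop:frob}
Let $P$ be a place of $F$ of degree $r$, different from the $Q_v$, and let $\bar A$ be the reduction of $A$ at $P$. The residue degree of $P$ in $L_m/F$ is the order of
$$\bar A\,\bar A^{(q)}\cdots\bar A^{(q^{r-1})}$$
modulo paths of length at least $m$.
\end{proposition}
\begin{proof}
Let $\sigma$ be the Frobenius element at a place of $L$ above $P$. Reducing at this place gives $\rho(\sigma)^{-1}\bar Y=\bar Y^{(q^r)}=\bar Y\bar A\bar A^{(q)}\cdots\bar A^{(q^{r-1})}$. So the product is conjugate to $\rho(\sigma)^{-1}$ by $\bar Y$.
\end{proof}

\section{The class field tower of $K_0$}\label{sec:cft}

We can now show that the recursion produces all unramified $p$-extensions in which the rational places split.

\begin{theorem}\label{thm:maximal}
The field $L$ is the maximal unramified Galois pro-$p$ extension of $K_0$ in which all rational places split completely.
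\end{theorem}
\begin{proof}
Let $\Omega$ be this maximal extension. It contains $L$ by Corollary~\ref{cor:galois}. It is Galois over $F$, and $\widetilde G=\Gal(\Omega/F)$ is a pro-$p$ group. We check the hypotheses of Proposition~\ref{prop:criterion} for $\widetilde G\to G$.

Since $\Omega/K_0$ is unramified, $\Omega/F$ is ramified only at the $Q_v$, and its inertia groups map injectively to $G$. By Proposition~\ref{prop:local} we can choose an inertia group $\widetilde B_v\subset\widetilde G$ above $Q_v$ that maps isomorphically onto $B_v$. This gives the sections.

Let $\chi:\widetilde G\to\Fp$ be a continuous homomorphism. Its restriction to $\widetilde B_v$ factors through $B_v/(B_v\cap U_2)$. By (\ref{eq:char}) it agrees there with the character of $\sum_a\lambda_{v,a}z_a$, for certain $\lambda_{v,a}\in\F$, where $a$ runs over the arrows of types $v+1,\dots,v+4$.

Each arrow $a$ has type $v+4$ for exactly one $v=v(a)$. The character of $\sum_a\lambda_{v(a),a}z_a$ factors through $G$, and we subtract it from $\chi$. The $z_a$ of types $v$ and $v+5$ are regular at $Q_v$. So we may now assume that $\lambda_{v,a}=0$ whenever $a$ has type $v+4$. We will show that then $\chi=0$.

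Put $g=\sum_{v,a}\lambda_{v,a}g_{v,a}$. By (Z5) the character $\chi-\chi_g$ is unramified everywhere. As the class number of $F$ is prime to $p$, it comes from a constant field extension. It therefore takes the same value on the Frobenius elements of all $P\in S$. But $\chi$ vanishes on these elements, because $S$ splits in $\Omega$. Hence $\Tr g(P)$ is constant on $S$, and (\ref{eq:indep}) gives $g=0$. So $\chi$ comes from a constant field extension in which a rational place splits, and $\chi=0$.
\end{proof}

\begin{corollary}\label{cor:layers}
For every $n\ge0$, the Hilbert $p$-class field of $K_n$ is $K_{n+1}$. The group $\Gal(K_{n+1}/K_n)$ is elementary abelian of order $q^{e_n}$, and
$$\lim_{n\to\infty}\frac{N(K_n)}{g(K_n)}=\frac{N(K_0)}{g(K_0)-1}>0.$$
\end{corollary}
\begin{proof}
Put $m=5\cdot2^n$. The Hilbert $p$-class field of $K_n$ is an unramified Galois $p$-extension of $K_0$ in which the rational places split. By Theorem~\ref{thm:maximal} it lies in $L$, so it is the maximal abelian subextension of $L/K_n$. By Lemma~\ref{lem:derived} this is $L_{2m}=K_{n+1}$. The group $G_m/G_{2m}$ embeds in the elementary abelian group $U_m/U_{2m}$, and its order is given by (\ref{eq:dim}).

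Finally, $N(K_n)=[K_n:K_0]N(K_0)$ and $g(K_n)-1=[K_n:K_0](g(K_0)-1)$. Since $N(K_n)$ is unbounded, the Hasse--Weil bound forces $g(K_0)\ge2$.
\end{proof}

Together with Corollary~\ref{cor:galois}, this proves Theorem~\ref{thm:main}.

\begin{remark}
The ranks of the $p$-class groups of the $K_n$ are unbounded, so $G$ is not $p$-adic analytic. For $d=1$ it is the pro-$p$ Iwahori subgroup of $\SL_6(\F[[t]])$. For $d\ge2$, the dimensions (\ref{eq:dim}) of its lower central quotients grow exponentially, since $\nu_m\le d^m$.
\end{remark}

\section{Class field towers inside $L$}\label{sec:sub}

Theorem~\ref{thm:maximal} turns the class field tower problem for subfields of $L$ into a question about $G$.

\begin{proposition}\label{prop:sub}
Let $W$ be an open normal subgroup of $G$ containing $G_5$, with fixed field $K\subset K_0$. Let $W'$ be the closed normal subgroup of $G$ generated by the six groups $W\cap B_v$. Then the union of the $p$-class field tower of $K$ is the fixed field of $W'$ in $L$.
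\end{proposition}
\begin{proof}
The compositum of this tower with $K_0$ is an unramified Galois pro-$p$ extension of $K_0$ in which the rational places split. So the tower lies in $L$. All rational places of $K$ split in $L$, so the tower is the maximal unramified subextension of $L/K$. The nontrivial inertia groups of $L/K$ are among the conjugates in $G$ of the $W\cap B_v$, and all these conjugates occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Write $R=\F\langle t_1,\dots,t_d\rangle/\mathfrak a$, and label the arrows of each type by $t_1,\dots,t_d$. A path is then a word together with a starting vertex. In this way $\mathfrak b_m=\mathfrak a_m^{\oplus6}$ is a subspace of $\Lambda_m$ with quotient $R_m^{\oplus6}$, and $\mathfrak b=\prod_m\mathfrak b_m$ is a closed two-sided ideal.

Let $K_R$ be the fixed field of $W=G\cap(1+\mathfrak b)U_5$. It is generated over $F$ by the elements $\sum_{|\pi|=m}\xi(\pi)y_\pi$, where $m\le4$ and $\xi$ is a linear form on $\Lambda_m$ vanishing on $\mathfrak b_m$. By Proposition~\ref{prop:sub} we have $G_R=G/W'$, where $W'$ is normally generated by the finite groups $B_v\cap(1+\mathfrak b)$. Adding their elements as relators to Corollary~\ref{cor:presentation} gives a finite presentation of $G_R$.

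Let $6\nmid m$. The space $\mathfrak b_m$ is additively generated by elements $s=\lambda\pi r\pi'$. Here $r$ is a defining relation of $R$ placed at some vertex, and $\pi,\pi'$ are paths, possibly empty. All paths occurring in $s$ run through the same sequence of vertices.

We show by induction on $m$ that $1+s\in W'$. If $m\le4$, then $1+s$ lies in some $B_v$ and we are done. If $m\ge5$, there are at least four positions for an admissible cut, and at most three of them are interior to $r$. Cutting at another one gives $s=s_1s_2$, where one factor is a shorter element of the same form, with distinct endpoints. Hence $1+s=[1+s_1,1+s_2]\in W'$.

Since also $W'\subset1+\mathfrak b$, the image of $W'\cap G_m$ in $G_m/G_{m+1}=\Lambda_m$ is exactly $\mathfrak b_m$. Therefore $\gamma_m(G_R)/\gamma_{m+1}(G_R)\cong R_m^{\oplus6}$.

If $R$ is infinite dimensional, all these quotients are nonzero and $G_R$ is infinite. If $R$ is finite dimensional, one of them vanishes. Then $\gamma_m(G_R)=1$ for that $m$, and $G_R$ is a quotient of the finite group $G/G_m$.
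\end{proof}

\begin{example}
Let $R$ be the commutative polynomial ring in $d$ variables. The $p$-class field tower of $K_R$ is infinite, and $\gamma_m(G_R)/\gamma_{m+1}(G_R)$ has order $q^{6\binom{m+d-1}{d-1}}$ for $6\nmid m$. For $6\mid m$ this group is a quotient of $\Lambda_1\otimes_{\Fp}\big(\gamma_{m-1}(G_R)/\gamma_m(G_R)\big)$. So over every finite field, polynomial growth of every degree occurs, as well as the exponential growth found in Theorem~\ref{thm:main}.
\end{example}

\end{document}
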